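\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Trace}{Trace}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ql}{{\overline{\mathbb Q}_\ell}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bB}{{\mathbf B}}
\newcommand{\bL}{{\mathbf L}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bX}{{\mathbf X}}
\newcommand{\bY}{{\mathbf Y}}
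\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\bb}{{\mathbf b}}
\newcommand{\bc}{{\mathbf c}}
\newcommand{\bh}{{\mathbf h}}
\newcommand{\br}{{\mathbf r}}
\newcommand{\bs}{{\mathbf s}}
\newcommand{\bv}{{\mathbf v}}
\newcommand{\bw}{{\mathbf w}}
\newcommand{\bx}{{\mathbf x}}
\newcommand{\by}{{\mathbf y}}
\newcommand{\bpi}{{\boldsymbol\pi}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CU}{{\mathcal U}}
\newcommand{\GF}{{\bG^F}}
\newcommand{\tG}{{\widetilde\bG}}
\newcommand{\tB}{{\widetilde B}}
\newcommand{\inv}{^{-1}}

\begin{document}
\title[Endomorphisms for arbitrary braids]
{Endomorphisms of Deligne-Lusztig varieties attached to arbitrary braids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study the action of the centralizer of an arbitrary braid on the cohomology
of its Deligne-Lusztig variety. For every finite reductive group we determine
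the effect of multiplying the braid by the full twist, and we show that the
traces are invariant under $\SL_2(\bbZ)$. For $\GL_n$ we compute all the traces.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We consider a connected reductive group $\bG$ over $\overline{\mathbb F}_p$ and
an isogeny $F$ of $\bG$ having a power which is a Frobenius endomorphism. The
prime $p$ is arbitrary, and Suzuki and Ree groups are allowed. Let $F^\delta$ be
the first power which is a split Frobenius endomorphism, say over a field with
$q^\delta$ elements. We write $(W,S)$ for the Weyl group, $B^+\subset B$ for its
braid monoid and braid group, $l$ for the length and $\bw\in B^+$ for the reduced
lift of $w\in W$. We put $N=l(w_0)$, where $w_0$ is the longest element, and
$\bpi=\bw_0^2$.

Let $\CB$ be the flag variety. A braid $\bb=\bs_1\cdots\bs_k\in B^+$ defines the
variety $\CO(\bb)$ of chains of Borel subgroups in successive relative positions
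$s_1,\ldots,s_k$, with its two ends $p',p'':\CO(\bb)\to\CB$. The Deligne-Lusztig
variety $\bX(\bb)$ is cut out by $p''=Fp'$. The centralizer $C_B(\bb F)$ acts on
$H^*_c(\bX(\bb),\Ql)$ by $\GF$-endomorphisms.

When $\bb$ is an $F$-root of $\bpi$, Brou\'e and Michel \cite{BMi} predicted that
this action is that of a cyclotomic Hecke algebra. Digne and Michel \cite{DM}
refined the prediction and established several cases. For $\bb=\bpi$ they
conjectured a formula for the virtual bimodule \cite[7.3]{DM}. They proved it, in
almost good characteristic, for split type $A_n$ and nine split types of small
rank \cite[7.4]{DM}. In split type $A$ they also obtained the Hecke relations for
all roots of $\bpi$ \cite[10.1]{DM}. Later Bonnaf\'e, Dudas and Rouquier
\cite{BDR} compared the multiplicities of unipotent characters for $\bw$ and
$\bpi\bw$. This gave them the $\GF$-modules $H^i_c(\bX(\bpi))$, and those of all
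roots of $\bpi$ in split type $A$. Recently Eteve \cite{Et} proved that the
cohomology groups are disjoint for a suitable root of each order and that, in
split groups, the centralizer of a good root generates the endomorphism algebra.

In these works the action of the centralizer is analysed for roots of powers of
$\bpi$. Here $\bb$ is any braid, and we prove three theorems.
\begin{itemize}
\item Theorem \ref{twist} describes the $\GF\times C_B(\bb F)$-module
$H^i_c(\bX(\bpi\bb))$ in terms of the cohomology of $\bX(\bb)$, for all groups
and in each degree. The theorem \cite[7.4]{DM} is part of the case $\bb=1$.
\item Theorem \ref{recip} is a reciprocity law, valid for all groups, which
exchanges the braid defining the variety with the braid acting on it.
\item Theorem \ref{typeA} computes the character of $\GF\times C_B(\bb)$ on
$\sum(-1)^iH^i_c(\bX(\bb))$ for every $\bb$ when $\GF=\GL_n(q)$.
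\end{itemize}
We do not obtain an analogue of the third theorem in other types. Its proof uses
the Nielsen-Thurston classification.

\section{Statements}

Put $\tG=\bG\rtimes\langle F\rangle$ and
$\tB=(B\times\bG)\rtimes\langle F\rangle$, where $\langle F\rangle$ is infinite
cyclic. The \emph{degree} of an element is its exponent of $F$. In section
\ref{action} we recall how to attach to $\beta\in\tB$ a graded vector space
$H(\beta)$, on which each $\xi\in\tB$ commuting with $\beta$ acts by an operator
$c_\xi$. For $\bb\in B^+$ one has $H(\bb F)=H^*_c(\bX(\bb))$, and the $c_\xi$
include the elements of $\GF$ and the operators $D_\bx$ of \cite{DM}. For a
unipotent character $\rho$ we set $H(\bb F)_\rho=\Hom_\GF(\rho,H(\bb F))$.

Let $a_\rho$ and $A_\rho$ be the valuation and the degree of the generic degree
of $\rho$. Let $\varepsilon_\rho=(-1)^r$, where $r$ is the relative semisimple
rank of the cuspidal support of $\rho$. There are three \emph{exceptional}
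families of unipotent characters: one in $E_7$, with $a+A=63$, and two in $E_8$,
with $a+A=105$ and $135$. Each consists of two characters in the principal series
and two characters with cuspidal support of type $E_7$.

\begin{theorem}\label{twist}
There is a permutation $\sigma$ of the unipotent characters such that the
following hold for all $\bb\in B$, all unipotent $\rho$ and all $i$.
\begin{itemize}
\item[(i)] The operator $c_\bpi$ acts on $H^i(\bb F)$ as the sum of the unipotent
elements of $\GF$. On $H^i(\bb F)_\rho$ it is the scalar
$\varepsilon_\rho q^{2N-a_\rho-A_\rho}$.
\item[(ii)] There is an isomorphism of $C_B(\bb F)$-modules
$$H^{i+4N-2A_\rho}(\bpi\bb F)_{\sigma\rho}\simeq H^i(\bb F)_\rho .$$
\item[(iii)] If $W$ is irreducible, $\sigma$ is the identity outside the
exceptional families. In each of these it exchanges the two principal series
characters, and it exchanges the two others.
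\end{itemize}
\end{theorem}

The shift in (ii) is that of \cite[Theorem B]{BDR}, where the braid action and
$\sigma$ do not appear. Our proof does not use that theorem.

Write $\Ql[\CB^F]=\bigoplus_\chi\rho_\chi\otimes\chi_q$, where $\chi_q$ runs over
the simple modules of the Hecke algebra $\CH_q$ of $W^F$. The two modules
$\chi_q$ in an exceptional family are exchanged by $q^{1/2}\mapsto-q^{1/2}$. So
the next statement gives the formula conjectured in \cite[7.3]{DM}.

\begin{corollary}\label{Xpi}
If $W$ is irreducible, then as $\GF\times\CH_q$-modules
$$H^i_c(\bX(\bpi))\simeq\bigoplus_{4N-2A_{\rho_\chi}=i}
\sigma(\rho_\chi)\otimes\chi_q .$$
\end{corollary}

All traces on graded spaces will be alternating traces. For commuting
$\beta,\xi\in\tB$ put $\tau(\beta,\xi)=\Trace(c_\xi\mid H(\beta))$.

\begin{theorem}\label{recip}
Let $\beta,\xi\in\tB$ commute and let
$\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(\bbZ)$. If
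$\beta$ and $\beta^a\xi^b$ have positive degree, then
$$\tau(\beta,\xi)=\tau(\beta^a\xi^b,\beta^c\xi^d).$$
\end{theorem}

For instance, let $F$ be split and $r>0$. Then the trace of $gD_\bx F^r$ on
$H(\bb F)$ is the trace of $D_\bb F\inv$ on $H(g\inv\bx\inv F^r)$. For $\bx=1$
this is the Shintani descent formula of Asai and of Digne and Michel
\cite{DM85}. Another special case, for roots of $\bpi$, is \cite[5.2.2]{DMR}.
Those cases are proved by counting fixed points. A general $D_\bx$ is not given
by a morphism satisfying the Lefschetz formula, and we use intersection theory
instead. The form of the statement is suggested by the secondary traces of
Ben-Zvi and Nadler \cite{BN}.

\section{The action of the braid group}\label{action}

The constructions of this section are known; see \cite{De}, \cite[\S1--2]{BDR}
and \cite[\S2.2]{Et}.

A \emph{kernel} is an object of $D^b_c(\CB\times\CB,\Ql)$, and $KL$ denotes the
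convolution $p_{13!}(p_{12}^*K\otimes p_{23}^*L)$. For $\bb\in B^+$ put
$\Delta(\bb)=(p',p'')_!\Ql$. Since $F$ is a universal homeomorphism, $\tG$ acts
on the \'etale site of $\CB$. For $\gamma\in\tG$ let $\Delta(\gamma)$ be the
constant sheaf on $\{(\gamma y,y)\}$, and put
$\Delta(\bb\gamma)=\Delta(\bb)\Delta(\gamma)$. Concatenation of chains gives
associative isomorphisms $\Delta(\beta)\Delta(\beta')\simeq\Delta(\beta\beta')$.
These kernels are invertible, the inverse of $\Delta(\bs)=j_!\Ql$ being
$j_*\Ql[2](1)$. Hence the kernels and the isomorphisms extend canonically to the
group $\tB$.

Let $H(K)$ be the cohomology of the restriction of $K$ to the diagonal, and put
$H(\beta)=H(\Delta(\beta))$. Exchanging the factors of $\CB\times\CB$ gives a
natural \emph{rotation} $H(KL)\simeq H(LK)$. We define $c_\xi$ as
$$H(\beta)=H(\Delta(\beta\xi\inv)\Delta(\xi))\xrightarrow{\ \sim\ }
H(\Delta(\xi)\Delta(\beta\xi\inv))=H(\xi\beta\xi\inv).$$
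Rotating past a product is rotating past each factor, and a complete rotation is
the identity. Thus $c_\xi c_{\xi'}=c_{\xi\xi'}$, and $c_\beta=1$ on $H(\beta)$.
For positive braids, rotation changes the starting point of a closed chain. So
$c_\bx=D_\bx^*$ when $\bx$ is a left divisor of $\bb$, and $c_\gamma=\gamma_*$
for $\gamma\in\tG$. The usual action of $F$ by pull-back is $c_F\inv$.

The Grothendieck ring of $\bG$-equivariant kernels is $\bbZ W$. Hence the Euler
characteristic of $H(\bb F)$ is the Deligne-Lusztig character $R_w$, where $w$ is
the image of $\bb$ in $W$. All constituents of $H(\bb F)$ are unipotent.

Let $\bb\mapsto\overline\bb$ be the automorphism of $B$ inverting the generators.
Verdier duality, shifted by $-2N$, commutes with convolution and exchanges
$\Delta(\bs)$ and $\Delta(\bs\inv)$. As the graph of $F$ is transverse to the
$\bG$-orbits, we get an isomorphism of $\GF$-modules
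\begin{equation}\label{dual}
H^i(\overline\bb F)\simeq H^{-i}(\bb F)^*.
\end{equation}

\section{Commuting pairs}

In this section we prove Theorem \ref{recip}. Since $c_\beta=1$, we have
$\tau(\beta,\xi)=\tau(\beta,\xi\beta)$. We need one more move.

\begin{proposition}\label{move}
If $\deg\xi\le0<\deg\beta\xi$, then $\tau(\beta,\xi)=\tau(\beta\xi,\xi)$.
\end{proposition}

This implies the theorem. Indeed, view the degree as a linear form on $\bbZ^2$,
and take an oriented basis with degrees $(m,n)$, where $m>0$. The first move
achieves $-m<n\le0$. If $n\neq0$, the second move then decreases $m$. So we reach
a basis with $n=0$. Two such bases have the same second vector, and their first
vectors differ by a multiple of it. They are therefore linked by the second move.

We begin with a form of Siebert's formula for virtual classes \cite{Si}. The
notation for Gysin maps, Chern classes and Segre classes is that of \cite{Fu}.

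\begin{lemma}\label{segre}
Let $V$ be an irreducible projective variety, and let
$M=V_r\subset\dots\subset V_0=V$ be closed subschemes. Assume that
$V_j\to V_{j-1}$ is a base change of a regular embedding $i_j$ with normal bundle
$N_j$, and that $E=\bigoplus_jN_j|_M$ has rank $\dim V$. Then
$i_r^!\cdots i_1^![V]$ is the zero-dimensional part of $c(E)\cap s(M,V)$.
\end{lemma}
\begin{proof}
By Jouanolou's device there is a torsor under a vector bundle on $V$ whose total
space is affine. Pull-back to it is injective on Chow groups and commutes with
the operations involved. So we may work with affine schemes.

The map $i_j^!$ is the virtual pull-back for the obstruction theory
$N_j^\vee[1]\to L_{V_j/V_{j-1}}$. This morphism lifts to $L_{V_j/V}$, because
$N_j^\vee$ is projective and $L_{V_{j-1}/V}$ lies in degrees $\le-1$. Direct sums
therefore give triples of obstruction theories compatible with the triangles of
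cotangent complexes. Virtual pull-backs compose in such triples
\cite[Theorem 4.8]{Ma}. So $i_r^!\cdots i_1^![V]$ is the intersection of the
normal cone $C_MV\subset E$ with the zero section, and
\cite[Example 4.1.8]{Fu} gives the result.
\end{proof}

In the situation of \ref{move}, write $\xi=\bx f\inv$ and $\beta\xi\inv=\by h$,
with $\bx,\by\in B$ and $f,h\in\tG$. The elements $f$ and $h$ commute. We have
$\deg f\ge0$, and $\gamma_k=hf^{-k}$ has positive degree for $k=0,1,2$. So all
these elements act by morphisms of varieties. For kernels $X,Y$ and a morphism
$\phi:XY\to YX$, let $\tau_k(\phi)$ be the trace of
$$H(YX^k)\xrightarrow{\text{rotation}}H(XYX^{k-1})
\xrightarrow{\ \phi\cdot1\ }H(YX^k).$$
The proposition says that $\tau_1(\phi)=\tau_2(\phi)$ when $X=\Delta(\xi)$,
$Y=\Delta(\beta\xi\inv)$ and $\phi$ is the canonical isomorphism.

A word in $S$ defines a smooth projective \emph{Bott-Samelson variety} $P$ of
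chains, in which consecutive terms are now allowed to be equal. We put
$C_P=(p',p'')_*\Ql$.

\begin{lemma}\label{BS}
Let $P,Q$ be Bott-Samelson varieties, and let $X=C_P\Delta(f\inv)$ and
$Y=C_Q\Delta(h)$. Then $\tau_1(\phi)=\tau_2(\phi)$ for every $\phi:XY\to YX$.
\end{lemma}
\begin{proof}
Let $P',P'',Q'$ be the Bott-Samelson varieties of the words obtained by applying
$h$, $\gamma_1$ and $f\inv$. We have morphisms $h:P\to P'$, $\gamma_1:P\to P''$
and $f:Q'\to Q$. We may view $\phi$ as a morphism $C_PC_{Q'}\to C_QC_{P'}$, that
is, as a homology class on the variety of squares
$$(P\times_\CB Q')\times_{\CB\times\CB}(Q\times_\CB P').$$
In this dictionary a transverse base change corresponds to Gysin pull-back, and
the map induced in cohomology is the action of the correspondence
(cf.\ \cite[\S8.6]{CG}). The fibres of Bott-Samelson morphisms are paved by affine
spaces, and so is the variety of squares. By linearity we may thus assume that
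$\phi$ is the class of an irreducible subvariety $V$, of dimension
$\dim(Q\times_\CB P')$. We denote the sides of a square by
$$x:a\to b,\qquad y':b\to d,\qquad y:a\to c,\qquad x':c\to d,$$
and we write $T_a,T_x,\ldots$ for the corresponding pull-backs of tangent bundles.

The spaces $H(XY)$ and $H(YX)$ are the cohomology of the smooth projective
varieties $E_1=\{(x,y')\}$ and $E'_1=\{(y,x')\}$ of chains with $d=\gamma_1a$.
Rotation is the pull-back by
$$r_1:E_1\to E'_1,\qquad(x,y')\mapsto(fy',hx).$$
By the Lefschetz formula for correspondences, $\tau_1(\phi)$ is the degree of the
class obtained from $[V]$ by two Gysin maps. The first imposes $d=\gamma_1a$, and
the second intersects with the graph of $r_1$ in $E_1\times E'_1$. The resulting
subscheme of $V$ is
$$M=\{y=fy',\ x'=hx\}.$$
Indeed these equations imply $a=fb$ and $d=hb$, hence $d=\gamma_1a$. In $K^0(M)$
the sum of the normal bundles is
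$$\mathcal N=T_d+T_{E'_1}=T_y+T_{x'}-T_c .$$
So $\tau_1(\phi)=\deg\big(c(\mathcal N)\cap s(M,V)\big)$ by \ref{segre}.

For $\tau_2$ we have varieties $E_2=\{(x,y',z)\}$ and $E'_2=\{(y,x',z)\}$, where
$z\in P''$ goes from $d$ to $e=\gamma_2a$. Rotation is the pull-back by
$$r_2:E_2\to E'_2,\qquad(x,y',z)\mapsto(fy',fz,\gamma_1x).$$
The class of $\phi\cdot1$ is $[V\times_\CB P'']$. So $\tau_2(\phi)$ is obtained
from $[V\times P'']$ by three Gysin maps: we impose $p'z=d$, then
$p''z=\gamma_2a$, and then we intersect with the graph of $r_2$. The last step
gives the equations $y=fy'$, $x'=fz$ and $z=\gamma_1x$, which imply the first
two. The resulting subscheme is therefore $M$, embedded by $z=\gamma_1x$. The sum
of the normal bundles is
$$T_d+T_e+T_{E'_2}=\mathcal N+T_z .$$
Since $P''$ is smooth, there is an exact sequence of cones
$$0\to T_z\to C_M(V\times P'')\to C_MV\to0,$$
as in \cite[Example 4.2.6]{Fu}. Hence $c(T_z)\cap s(M,V\times P'')=s(M,V)$, and
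\ref{segre} gives $\tau_2(\phi)=\tau_1(\phi)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{move}]
Call a finite decreasing filtration on a kernel over $\mathbb F_{q^\delta}$
\emph{standard} if $\gr^i=K^i[-i]$, where $K^i$ is a sum of kernels
$C_P[2a](a)$. Each $K^i$ is then pure of weight $0$. The kernel $\Delta(\bs)$ has
such a filtration, with $K^0=C_s$ and $K^1=\Delta(1)$. So does $\Delta(\bs\inv)$,
with $K^{-1}=\Delta(1)$ and $K^0=C_s[2](1)$. By convolution we get standard
filtrations on $\Delta(\bx)$ and $\Delta(\by)$, hence filtrations on
$X=\Delta(\xi)$ and $Y=\Delta(\beta\xi\inv)$.

After removing the factor $\Delta(\gamma_1)$, the canonical isomorphism $\phi$
becomes an $F^\delta$-invariant morphism $K\to L$ between kernels with standard
filtrations. By \cite[3.1.3]{BBD}, the obstruction to lifting it to the filtered
derived category lies in an iterated extension of subquotients of the spaces
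$\Ext^{i-j}(K^i,L^j)$ with $i>j$. These have weights $\ge i-j>0$ by
\cite[5.1.15]{BBD}. The obstruction is invariant, so it vanishes.

Rotation preserves the filtrations, so $\tau_k(\phi)=\tau_k(\gr\phi)$. Write
$\gr X=\bigoplus X_i$ and $\gr Y=\bigoplus Y_j$, where the summands are shifts of
kernels as in \ref{BS}. Let $\phi_{ij}:X_iY_j\to Y_jX_i$ be the components of
$\gr\phi$. For $k=2$ our operator sends $H(Y_jX_iX_{i'})$ into the sum of the
spaces $H(Y_{j'}X_{i''}X_i)$, so only terms with $i=i'=i''$ and $j=j'$ contribute
to the trace. Thus $\tau_k(\phi)=\sum_{i,j}\tau_k(\phi_{ij})$ for $k=1,2$.

It remains to remove the shifts. Tensor two kernels with graded lines $I,J$, and
tensor the morphism with the symmetry $I\otimes J\to J\otimes I$. This multiplies
$\tau_k$ by the trace of the identity of $J$ and by the trace of the cyclic
permutation of $I^{\otimes k}$. The product of these is $(-1)^{\deg I+\deg J}$,
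which does not depend on $k$. We conclude by \ref{BS}.
\end{proof}

\section{The element $\bpi$}

We now prove Theorem \ref{twist}. Let $\CU$ be the unipotent variety of $\bG$, and
let $K$ be the direct image with compact supports of $\Ql$ under
$\CU\times\CB\to\CB\times\CB$, $(u,y)\mapsto(uy,y)$.

\begin{proposition}\label{kawanaka}
There is a $\tG$-equivariant isomorphism $\Delta(\bpi)\simeq K$.
\end{proposition}

For functions this is an identity of Kawanaka \cite{Ka}. Trinh \cite{Tr}
conjectured a topological form, and closely related results for monodromic sheaves
are in \cite{BT}. We include a proof valid for all $p$. The idea of making the
objects perverse with $\Delta(\bw_0\inv)$ comes from \cite{BFO}.

\begin{proof}
Let $\mu:\widetilde\CU=\{(u,\bB_1)\mid u\in R_u(\bB_1)\}\to\CU$ be the Springer
map. The perverse sheaf $\mu_*\Ql[2N]$ is semisimple, and $\Ql[2N]$ is its unique
simple summand with full support \cite{BMa}. For a locally closed subset $\Omega$
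of the poset $W$, let $\bZ_\Omega\subset\widetilde\CU\times\CB$ consist of the
$(u,\bB_1,\bB_2)$ such that the position of $(\bB_1,\bB_2)$ is in $\Omega$. Let
$K_\Omega$ be the direct image with compact supports of $\Ql$ under
$(u,\bB_1,\bB_2)\mapsto({}^u\bB_2,\bB_2)$. The projection $\mu_*\Ql\to\Ql$ gives a
split epimorphism $K_W\to K$.

The map $(u,\bB_1,\bB_2)\mapsto({}^u\bB_2,\bB_1,\bB_2)$ makes $\bZ_w$ an affine
bundle of rank $N-l(w)$ over the variety of chains of type $(w\inv,w)$. So if we
put $\Delta_w=\Delta(\bw)[l(w)]$, then $K_w\simeq\Delta_{w\inv}\Delta_w[-2N]$. In
particular $K_{w_0}=\Delta(\bpi)$. We show that $K_{w_0}\to K_W\to K$ is an
isomorphism.

Call a kernel perverse if its shift by $N$ is a perverse sheaf, and put
$\Psi(M)=\Delta_{w_0}\inv M[2N]$. Convolution with $\Delta_v$ on either side is
left $t$-exact, by Artin's theorem, so its inverse is right $t$-exact. Hence
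$\Psi(K_w)=\Delta_{ww_0}\inv\Delta_w$ is perverse. It follows that all
$\Psi(K_\Omega)$ and $\Psi(K)$ are perverse, and that $\Psi(K_\Omega)$ is a
subobject of $\Psi(K_W)$ when $\Omega$ is upward closed.

Let $w\ne w_0$ and choose $s\in S$ with $sw>w$. Let $\bP$ be the parabolic
subgroup of type $s$ containing $\bB_1$. The condition $u\in R_u(\bP)$ defines a
smooth divisor in $\widetilde\CU$, which is a $\mathbb P^1$-bundle over
$\widetilde\CU_s=\{(u,\bP)\mid u\in R_u(\bP)\}$. For $\Omega$ stable under left
multiplication by $s$, define $L_\Omega$ in the same way as $K_\Omega$, from the
complex $\Ql[-2]$ on $\widetilde\CU_s\times\CB$. Pull-back to the divisor followed
by the Gysin map gives $L_\Omega\to K_\Omega$. It has two properties.
\begin{itemize}
\item[(a)] If $sv>v$, then $L_{\{v,sv\}}\to K_{\{v,sv\}}\to K_v$ is an
isomorphism. Indeed the divisor meets $\bZ_v$ transversally in an affine
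subbundle of codimension one, which maps isomorphically onto the variety defining
$L_{\{v,sv\}}$.
\item[(b)] The composite $L_W\to K_W\to K$ is zero. Indeed
$\widetilde\CU_s\to\CU$ is semismall onto a proper closed subset. So the composite
comes from a morphism from a perverse sheaf supported on that subset to the simple
perverse sheaf $\Ql[2N]$.
\end{itemize}
The set $\{v\ge w\}$ is stable under $s$. By (a), $\Psi(L_{\ge w})$ is perverse and
maps onto the quotient $\Psi(K_w)$ of $\Psi(K_{\ge w})$. By (b), $\Psi(K_{\ge w})$
therefore has the same image in $\Psi(K)$ as
$\Psi(K_{>w})=\sum_{v>w}\Psi(K_{\ge v})$. Decreasing induction on $w$ shows that
$\Psi(K_{w_0})\to\Psi(K)$ is surjective.

The stalk of $K$ at $({}^{\dot w}\bB,\bB)$ is $H^*_c(\CU\cap\dot w\bB)$. The
maximal torus acts on $\CU\cap\dot w\bB$ by conjugation, with one fixed point if
$w=1$ and none otherwise. So $K$ has class $1$ in $\bbZ W$, as does
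$\Delta(\bpi)$. The kernel of our surjection is a perverse sheaf of class zero,
hence is zero.
\end{proof}

Let $\bY=\{y\in\bG\mid yF(y)\inv\in\CU\}$, on which $\GF$ acts on both sides. For
a graded $\GF$-module $V$ put $\Pi(V)=H^*_c(\bY)\otimes_{\Ql\GF}V$. For a
$\bG$-equivariant kernel $M$ we abbreviate $H(M\Delta(F))$ to $H_F(M)$.

\begin{lemma}\label{Pi}
There is a natural isomorphism $H_F(\Delta(\bpi)M)\simeq\Pi(H_F(M))$. If $M$ is
defined over $\mathbb F_{q^\delta}$, then $F^\delta$ corresponds to
$F^\delta\otimes F^\delta$. If $M=\Delta(\bb)$, then $c_\bx$ corresponds to
$1\otimes c_\bx$ for $\bx\in C_B(\bb F)$, and $c_{\bb F}$ corresponds to
$F\inv\otimes1$.
\end{lemma}
\begin{proof}
Let $\xi=\bx\gamma\in\tB$. The isomorphisms
$\Delta(\xi)\Delta(u)\simeq\Delta(\gamma u\gamma\inv)\Delta(\xi)$ form a family
over $u\in\CU$. They give $\Delta(\xi)K\simeq K\Delta(\xi)$, multiplicatively in
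$\xi$. An invertible kernel has only scalar endomorphisms. So, through
\ref{kawanaka}, these isomorphisms differ from the canonical ones by a character
of $\tB$. This character is trivial on $\tG$ by equivariance.

For $\xi=\bs$, both isomorphisms come from isomorphisms of irreducible varieties
over $\CB^2$. So both preserve the fundamental classes in the top degree of
$H^*(\CB^2,-)$. Moreover, convolution with $\Delta(\bs)$ on either side shifts
this functor by $2$. Hence the isomorphism \ref{kawanaka} rescales the fundamental
classes by the same constant on both sides. The character is thus trivial.

Consequently $H(\bpi\beta)$ is the cohomology with compact supports of a complex
on $\CU$ with stalks $H(u\beta)$, and $c_\xi$ is induced by the maps $c_\xi$
between the stalks. In the same way $H_F(\Delta(\bpi)M)$ comes from a complex with
stalks $H_F(\Delta(u)M)$. If $u=yF(y)\inv$, conjugation by $y$ identifies this
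stalk with $H_F(M)$. So the complex is trivialized on the $\GF$-torsor
$\bY\to\CU$, which gives the isomorphism and the action of $F^\delta$. The last
assertions follow from $c_\xi c_y=c_{\gamma y\gamma\inv}c_\xi$.
\end{proof}

We recall some facts on the Alvis-Curtis duality $D$; see \cite[\S3.4]{GM}. The
dual of the regular character is $|\GF|_{p'}$ times the characteristic function
of $\CU^F$. So $\sum_{u\in\CU^F}\rho(u)=q^N(D\rho)(1)\ne0$ for every irreducible
$\rho$, and the central element $\omega=\sum_{u\in\CU^F}u$ is invertible. For
unipotent $\rho$ one has
$(D\rho)(1)=\varepsilon_\rho q^{N-a_\rho-A_\rho}\rho(1)$. Hence $\omega$ acts on
$\rho$ by $\omega_\rho=\varepsilon_\rho q^{2N-a_\rho-A_\rho}$.

\begin{lemma}\label{perm}
There are a permutation $\sigma$ of the unipotent characters and integers $n_\rho$
such that $\Pi(\rho)\simeq(\sigma\rho)[-n_\rho]$. One has
$\langle R_w,\sigma\rho\rangle=(-1)^{n_\rho}\langle R_w,\rho\rangle$ for all $w$.
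In particular $\sigma$ preserves $a_\rho$ and $A_\rho$.
\end{lemma}
\begin{proof}
A nonzero $\GF$-module $V$ defines, through the Lang map, a local system on $\bG$.
Its trace function is a nonzero class function on $\GF$. The convolution of this
local system with the constant sheaf of $\CU$ is equivariant for $F$-conjugation,
and its stalks are isomorphic to $\Pi(V)$. By the Lefschetz formula, convolution
multiplies the trace function by $\omega$ (for Suzuki and Ree groups see
\cite[\S11]{DL}). So $\Pi(V)\ne0$.

Thus neither $\Pi$ nor $\overline\Pi:V\mapsto\Pi(V^*)^*$ decreases the length of a
module. By \eqref{dual}, \ref{Pi} and $\overline\bpi=\bpi\inv$, we have
$\overline\Pi\,\Pi(H(\bw F))\simeq H(\bw F)$. Hence $\Pi$ sends each unipotent
character to a shifted unipotent character. Every one is reached, since
$H(\bw F)=\Pi(H(\bpi\inv\bw F))$. Finally $H(\bw F)$ and $H(\bpi\bw F)$ both have
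Euler characteristic $R_w$, and the multiplicities in the $R_w$ determine the
generic degree.
\end{proof}

\begin{proof}[Proof of \ref{twist} (i)]
By Schur's lemma $F$ acts on $\Pi(\rho)$ by a scalar $\phi_\rho$. On
$H(\bpi\bb F)$ we have $c_\bpi c_{\bb F}=1$, that is,
$1\otimes c_\bpi=F\otimes1$. So $c_\bpi$ acts on $H(\bb F)_\rho$ by $\phi_\rho$,
for every $\bb$. Now let $\beta=\bw F$ and $g\in\GF$. Then
$$\tau(\beta,\bpi g)=\tau(\bpi g\beta,\beta\inv)
=\sum_{u\in\CU^F}\tau(ug\beta,\beta\inv)=\sum_{u\in\CU^F}\tau(\beta,ug).$$
The outer equalities are Theorem \ref{recip}. The middle one is the Lefschetz
formula for the complex on $\CU$ with stalks $H(ug\beta)$, on whose cohomology
$c_\beta\inv$ is a pull-back by $F$. Therefore
$\phi_\rho\langle R_w,\rho\rangle=\omega_\rho\langle R_w,\rho\rangle$ for all $w$,
and $\phi_\rho=\omega_\rho$.
\end{proof}

\begin{proof}[Proof of \ref{twist} (ii)]
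By \ref{Pi} and \ref{perm} it suffices to show that $n_\rho=4N-2A_\rho$. Let $L_x$
be the intersection complex extending $\Ql[l(x)](l(x)/2)$ from the orbit of
$x\in W$; it is pure of weight $0$. Let $\mathbf a$ be Lusztig's function. We use
three known facts; see \cite[Ch.~13--15]{Lu03} and \cite[1.3, 2.4]{Lu15}.
\begin{itemize}
\item[(a)] If $\rho$ occurs in $H_F(L_x)$, then $x$ lies above the two-sided cell
of $\rho$. In particular $\mathbf a(x)\le N-A_\rho$ and
$\mathbf a(xw_0)\ge a_\rho$.
\item[(b)] The kernel $L_xL_y$ is a sum of kernels $L_z[j]$ with
$|j|\le\mathbf a(z)$ and with $z$ below $x$ and $y$ in the two-sided order. Then
$\mathbf a(z)\ge\mathbf a(x),\mathbf a(y)$.
\item[(c)] The kernel $\Delta(\bw_0)$ is an iterated extension of kernels
$L_x[-N]$, twisted to weights $\le-\mathbf a(xw_0)$. This follows from the
Kazhdan-Lusztig inversion formula and the inequality
$l(v)-2\deg P_{1,v}\ge\mathbf a(v)$. Dually, $\Delta(\bw_0\inv)$ is built from
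kernels $L_x[N]$ of weights $\ge\mathbf a(xw_0)$.
\end{itemize}
The kernels $\Delta(\bw_0\inv)L_y$ generate the equivariant derived category, so
some $H^i_F(\Delta(\bw_0\inv)L_y)_\rho$ is nonzero. Let $m$ be one of its weights.
By the three facts and purity, $m\ge i+a_\rho$. By \ref{Pi} and (i), the weight
$m+2(2N-a_\rho-A_\rho)$ occurs in $H_F^{i+n_\rho}(\Delta(\bw_0)L_y)_{\sigma\rho}$.
For the same reasons this weight is at most $i+n_\rho-a_\rho$. Hence
$n_\rho\ge4N-2A_\rho$.

Now choose $y$ such that $\rho$ occurs in $H_F(L_y)$. By (b) and (c), the kernel
$\Delta(\bpi^k)L_y$ is built from kernels $L_z[j-2kN]$ with
$|j|\le2k\,\mathbf a(z)$. By (a), $\rho$ occurs in $\Pi^k(H_F(L_y))$ only in
degrees $\le k(4N-2A_\rho)+N$. Let $k$ tend to infinity with $\sigma^k=1$. We find
that the mean of the integers $n_{\rho'}$ over the $\sigma$-orbit of $\rho$ is at
most $4N-2A_\rho$. So all of them are equal to this number.
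\end{proof}

\begin{proof}[Proof of \ref{twist} (iii)]
The modules $H(\bb F)_\rho$ depend only on the adjoint group, so we assume $\bG$
simple. The eigenvalues of $F^\delta$ on $H(\bb F)_\rho$ lie in a class
$\lambda_\rho\in\Ql^\times/q^{\delta\bbZ}$ which is independent of $\bb\in B^+$
\cite[3.3.4]{DMR}. By \ref{Pi} and (i) we have
$\lambda_{\sigma\rho}=\varepsilon_\rho^\delta\lambda_\rho$. Since $n_\rho$ is
even, $\rho$ and $\sigma\rho$ have the same multiplicities in all $R_w$, and so
lie in the same family.

Outside the exceptional families, a unipotent character is determined by these
multiplicities and by $\lambda_\rho$; see \cite[\S6]{DM90} and
\cite[Theorem 4.5.11]{GM}. The list of cuspidal unipotent characters shows that
$\varepsilon_\rho^\delta=-1$ exactly when the cuspidal support of $\rho$ has type
$E_7$. So $\sigma$ is trivial outside the exceptional families, and in each of
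them it exchanges the two characters outside the principal series.

It remains to see that $\sigma$ moves the other two. Here $F$ is split. For a
class function $f$ on $\GF$ put $(\Sh f)(g)=f(y\inv gy)$, where $gF=yFy\inv$. This
is an invertible operator. Let $\bc$ be the lift of a Coxeter element. Theorem
\ref{recip} gives $\tau(\bpi^{-k}F,g\bpi^k\bc)=\tau(g\bc F,g\bpi^k\bc)$. By (i)
and (ii) this reads
$$\sum_\rho\Trace(c_\bc\mid H(F)_\rho)\,\omega_\rho^k\,\sigma^{-k}\rho
=\sum_\rho\Trace(F\mid H(\bc F)_\rho)\,\omega_\rho^k\,\Sh\rho$$
for all $k$. A character $\rho$ with cuspidal support of type $E_7$ occurs exactly
once in $H(\bc F)$, by the tables of \cite{Lu76}. So the sequence
$k\mapsto(-q^{2N-a_\rho-A_\rho})^k$ has a nonzero coefficient on the right. On the
left only principal series characters occur, and they have $\omega_\rho>0$. Hence
$\sigma$ moves a principal series character with the same value of $a+A$. This
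value distinguishes the exceptional families, which finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Xpi}]
Let $\bx\in C_{B^+}(F)$ and $g\in\GF$. By Theorem \ref{recip} we have
$\tau(F,g\bx)=\tau(g\bx F,F\inv)$. This is the number of rational chains of type
$\bx$ from a point $y$ to $gy$, which is the trace of $gT_\bx$ on $\Ql[\CB^F]$. So
\begin{equation}\label{hecke}
\Trace(c_\bx\mid H(F)_{\rho_\chi})=\chi_q(T_\bx).
\end{equation}
This extends to all $\bx\in C_B(F)$, as $\bpi$ acts by the same scalar on both
sides. The action on $H^*_c(\bX(\bpi))$ factors through the semisimple algebra
$\CH_q$ by \cite[5.3.4]{DMR}, so \ref{twist} (ii) gives the corollary.
\end{proof}

\section{Arbitrary braids in type $A$}

Let $\bG=\GL_n$ with its standard Frobenius endomorphism, so that $B=B_n$ is the
braid group of $n$ points of $\bbC$. For a partition $\lambda$ let $s_\lambda$ be
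the Schur function and $c(\lambda)$ the sum of the contents. Let $\rho_\lambda$ be
the corresponding unipotent character, with $\rho_{(n)}$ trivial. Then
$N-a_{\rho_\lambda}-A_{\rho_\lambda}=c(\lambda)$.

We view two commuting braids as a homomorphism $\alpha:A\to B_n$, where $A$ is an
oriented lattice of rank $2$. For $\nu,\theta\in\Hom(A,\bbZ)$ put
$\nu\wedge\theta=\nu(u)\theta(v)-\nu(v)\theta(u)$, where $(u,v)$ is any oriented
basis.

Let $\nu\ne0$, choose $(u,v)$ with $\nu(u)>0$, and let $\gamma,\gamma'\in\tG$ be
commuting elements of degrees $\nu(u),\nu(v)$. The element $\gamma'$ commutes with
the Hecke algebra on $\Ql[\CB^\gamma]$, so it acts on each representation
$\rho_\lambda$ of $\bG^\gamma$. Let $\rho_\lambda(\gamma,\gamma')$ be its trace.
Conjugate $\gamma$ to $F^{\nu(u)}$ and decompose into isotypic parts. We get
unique numbers $z_\lambda$, independent of $\gamma$ and $\gamma'$, such that
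\begin{equation}\label{z}
\tau(\alpha(u)\gamma,\alpha(v)\gamma')
=q^{(\nu\wedge l\alpha)/2}\sum_\lambda z_\lambda\,\rho_\lambda(\gamma,\gamma').
\end{equation}
By the Jacobi-Trudi formula, $\rho_\lambda(\gamma,\gamma')$ is a fixed linear
combination of the numbers of fixed points of the group
$\langle\gamma,\gamma'\rangle$ on the partial flag varieties. So by Theorem
\ref{recip} the symmetric function
$$z(\alpha,\nu)=\sum_\lambda z_\lambda s_\lambda$$
does not depend on the basis $(u,v)$. Taking $\alpha=(\bb,\bx)$ and $\nu=(1,0)$,
the trace of $g\bx$ on $H(\bb F)$ is
$q^{l(\bx)/2}\sum z_\lambda\rho_\lambda(g)$.

We shall compute $z(\alpha,\nu)$ by induction on $n$ from the following normal
form.

\begin{lemma}\label{NT}
Let $n\ge2$. After conjugating $\alpha$, one can find an oriented basis $(u,v)$,
coprime integers $j$ and $d\ge1$, and disjoint discs containing the $n$ points,
with the following properties.
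\begin{itemize}
\item[(i)] The discs are permuted by $\alpha(A)$, and each contains fewer than $n$
points.
\item[(ii)] One disc $D_0$, which may contain no point, is centred at $0$ and does
not move.
\item[(iii)] The braid $\alpha(u)$ moves the centres of the other discs by the
rotation through $2\pi j/d$. The braid $\alpha(v)$ moves them by the inverse
image under $z\mapsto z^d$ of a braid $\by$ in $\bbC^\times$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose an invariant family of $k\ge2$ nonempty discs containing the points, with
$k$ minimal. Collapsing the discs gives $A\to B_k$, and by minimality the image
preserves no essential multicurve. The canonical reduction system of a braid is
preserved by its centralizer, so each element of the image is periodic or
pseudo-Anosov. The centralizer of a pseudo-Anosov braid is virtually cyclic modulo
$\bpi$. Hence $A\to B_k/\langle\bpi\rangle$ is not injective, and some primitive
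$u\in A$ has periodic image. A periodic braid is conjugate to a rotation, through
$2\pi j/d$ say, and its centralizer consists of the braids symmetric under this
rotation. For these facts see \cite{GW} and \cite{BDM}. If $d>1$, at most one disc
is centred at $0$ and the others avoid $0$. If $d=1$, we move all the strands off
$0$.
\end{proof}

Let $D_0,D_1,\ldots$ represent the orbits of $A$ on the discs. Let $n_i$ be the
number of points in $D_i$ and let $A_i\subset A$ be its stabilizer. The motion
inside $D_i$ is a homomorphism $\alpha_i:A_i\to B_{n_i}$. For $i\ge1$ we read it
in the frame given by the radial direction.

Write $x^a$ for the element of the group algebra $\bbQ[\frac12A]$ defined by $a$,
and put $Q=x^u$, $t=x^{-v}$ and $e=(n-n_0)/d$. The braid group of $e$ points of
$\bbC^\times$, placed in order on a ray, is generated by the half twists $T_i$ and
by the braids $X_i$ in which the $i$-th point goes once round its circle. Its
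group algebra, modulo the relations
\begin{equation}\label{quad}
(T_i-Q^{d/2})(T_i+Q^{-d/2})=0,
\end{equation}
is the affine Hecke algebra $\widehat\CH_e$.

Suppose that $\lambda$ is obtained from $\mu$ by adding $e$ rim hooks of size $d$.
Let $\sgn(\lambda/\mu)$ be $-1$ to the sum of their leg lengths. Let
$\chi^{\lambda/\mu}$ be the character of the skew shape representation of
$\widehat\CH_e$ attached to the $d$-quotient of $\lambda/\mu$ (see \cite{Ra}).
This representation has a basis indexed by the sequences
$\mu=\lambda^0\subset\dots\subset\lambda^e=\lambda$ of additions of such hooks.
The element $X_i$ acts by $Q^{(c(\lambda^i)-c(\lambda^{i-1}))/d}$, and $T_i$ acts
by Young's seminormal formulas.

\begin{theorem}\label{typeA}
For each $\alpha:A\to B_n$ there is a symmetric function $Z(\alpha)$, with
coefficients in $\bbQ[\frac12A]$ and independent of $p$ and $q$, which specializes
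to $z(\alpha,\nu)$ under $x^a\mapsto q^{\nu(a)}$ for every $\nu\neq0$. For
$n\le1$ it is $s_{(n)}$. For $n\ge2$ and $\alpha$ as in \ref{NT},
$$Z(\alpha)=\sum_{\mu,\lambda}\langle Z(\alpha_0),s_\mu\rangle\,
\sgn(\lambda/\mu)\;t^{j(c(\lambda)-c(\mu))/d}\;\chi^{\lambda/\mu}(h)\;s_\lambda .$$
Here $h\in\widehat\CH_e$ is obtained from $\by$ as follows. Each strand is
replaced by as many parallel strands, in the radial frame, as its disc has points.
Then, for each $i\ge1$, the element
$\sum_\kappa\langle Z(\alpha_i),s_\kappa\rangle\,e_\kappa$ is inserted at $D_i$,
where $e_\kappa$ is a seminormal primitive idempotent of shape $\kappa$ in the
Hecke algebra of $B_{n_i}$ with relations \eqref{quad}.
\end{theorem}

We make three observations before the proof.

First, on a line $\nu(u')=m>0$, with $u'$ primitive, $z(\alpha,\nu)$ is a linear
combination of exponential functions of $\nu$. Indeed its coefficients are, up to
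a power of $q$, traces of $c_\bx F^r$ on fixed spaces. So a linear identity
between such functions, with coefficients in $\bbQ[\frac12A]$, holds for all
$\nu\ne0$ as soon as it holds on an open half-plane. We call this
\emph{continuation}.

Next, for $\theta:A\to\bbZ$ we have
\begin{equation}\label{frame}
\langle z(\bpi^\theta\alpha,\nu),s_\lambda\rangle
=q^{(\nu\wedge\theta)c(\lambda)}\langle z(\alpha,\nu),s_\lambda\rangle .
\end{equation}
This follows from \ref{twist} (i), in a basis whose first vector is killed by
$\theta$, and from continuation.

Finally, by \eqref{hecke}, if $\alpha=(1,\bh)$ in a basis whose first vector has
degree $m>0$, then
\begin{equation}\label{span}
z(\alpha,\nu)=\sum_\lambda\chi^\lambda(\bh)\,s_\lambda ,
\end{equation}
where the $\chi^\lambda$ are the characters of the Hecke algebra with relations
$(T-q^{m/2})(T+q^{-m/2})=0$. These functions span the symmetric functions of
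degree $n$.

\begin{lemma}\label{trans}
Consider braids which permute a given family of discs.
\begin{itemize}
\item[(i)] If $\nu$ and the motion of the discs are fixed, then $z(\alpha,\nu)$ is
a multilinear function of the $z(\alpha_i,\nu|_{A_i})$.
\item[(ii)] Let $\bx\in C_B(\bb)$ be a positive braid supported in an orbit of $d$
discs under $\bb$. Let $\bb_1$ and $\bx_1$ be the braids induced by $\bb^d$ and
$\bx$ in one of them, and let $m>0$. Then a polynomial which kills $c_{\bx_1}$ on
$H(\bb_1F^{md})$ kills $c_\bx$ on $H(\bb F^m)$.
\end{itemize}
\end{lemma}
\begin{proof}
The argument extends that of \cite[5.2.9, 5.2.10]{DMR}. For (i) it is enough to
treat finitely many $\alpha$ at a time. A change of frames multiplies the
$\alpha_i$ by powers of their full twists. So by \eqref{frame} we may change the
frames, and we may multiply $\alpha$ by any $\bpi^\theta$.

Align the discs on the real axis and use constant frames. The discs define a Levi
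subgroup $\bL$. Write $\alpha=(\bb,\bx)$ and $\nu=(m,-r)$ with $m>0$. Then
$\bb=\bb_\bL\bw$ and $\bx=\bx_\bL\bv$, where $\bb_\bL,\bx_\bL$ are braids of $\bL$
and $\bw,\bv$ move the discs by translations. Let $w,v$ be the corresponding
permutations of the factors of $\bL$. Multiply $\bx$ and then $\bb$ by high powers
of $\bpi$. We may then assume that $\bx_\bL$, $\bv$ and the two factors of
$\bx\inv\bb$ are positive.

A positive crossing of two adjacent discs replaces a step
$V_1\subset V_2\subset V_3$ of a partial flag by $V_1\subset V'_2\subset V_3$,
where $V_3/V_1=V_2/V_1\oplus V'_2/V_1$. This identifies the graded pieces of the
two partial flags, and complete flags in these pieces are transported accordingly.
Consider partial flags equipped with bases of their graded pieces. Let $\bY_\bw$
be the variety of chains of type $\bw$ of such objects, with bases transported
along the chain, whose last term is the image of the first under $F^m$. Then
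$$\bX(\bb F^m)=\bY_\bw\times_{\bL^{wF^m}}\bX_\bL(\bb_\bL wF^m),$$
where the notation now shows the Frobenius endomorphism. Since $\bx$ divides
$\bb$, the operator $c_\bx$ is induced by moving the starting point of the chain.
This is the product of the shift by $\bv$ on the first factor and the shift by
$\bx_\bL v$ on the second.

By the K\"unneth formula, $\tau(\bb F^m,g\bx F^{-r})$ is therefore a linear
combination of the traces of $y\bx_\bL vF^{-r}$ on the second factor, for
$y\in\bL^{wF^m}$. The coefficients do not depend on $\bb_\bL$ and $\bx_\bL$. The
second factor is a product over the orbits of $w$ on the discs. By restriction of
scalars \cite[2.3.3]{DMR}, an orbit of length $d$ contributes the variety attached
to $F^{md}$ and to the braid induced by $\bb^d$ in one disc. Our operator permutes
these varieties, and its trace on a cycle of them is the trace of the first return
map. So its trace is a product over $i$ of expressions \eqref{z} for the
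$\alpha_i$, in which $\gamma$ and $\gamma'$ do not depend on $\bb_\bL,\bx_\bL$.
Lastly, $\nu\wedge l\alpha$ is the sum of the corresponding numbers for the
$\alpha_i$ and for $(\bw,\bv)$. This proves (i).

For (ii) we have $\bv=1$, and we only multiply $\bb$ by a power of $\bpi$. By
\ref{twist} (ii) this does not change the two modules up to shifts. The operator
$c_\bx$ then acts as $c_{\bx_1}$ on one factor of the product above and trivially
on the others.
\end{proof}

The operators in the next lemma are those by which torus knots act on the skein
module of the annulus; cf.\ \cite{MS}.

\begin{lemma}\label{layer}
Suppose that there are exactly $d$ points outside $D_0$, equally spaced on a
circle around it. Suppose that $a\in A$ rotates them through $2\pi\theta(a)/d$,
where $\theta:A\to\bbZ$ is surjective modulo $d$. Then $z(\alpha,\nu)$ is the
image of $z(\alpha_0,\nu)$ under
$$s_\mu\mapsto\sum_\lambda\sgn(\lambda/\mu)\,
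q^{(\nu\wedge\theta)(c(\lambda)-c(\mu))/d}\,s_\lambda,$$
where $\lambda/\mu$ runs over the rim hooks of size $d$.
\end{lemma}
\begin{proof}
Choose a basis in which $\theta=(0,k)$; then $k$ is prime to $d$. By continuation
we may assume that its first vector has degree $m>0$. By \ref{trans} (i) and
\eqref{span} we may assume that $\alpha_0=(1,\bh)$. Then $\alpha=(1,\bh\br)$,
where $\br$ centralizes $B_{n_0}$ and $\br^d=(\bpi_n\bpi_{n_0}\inv)^k$.

By \eqref{span} we need the trace of $\br$ on the multiplicity space of $\chi^\mu$
in $\chi^\lambda$. Take the Hecke algebras with a generic parameter $y$. On this
space $y^{-k(c(\lambda)-c(\mu))/d}\br$ has finite order, so its trace is constant.
At $y=1$ the trace is the value of a skew character of the symmetric group at a
$d$-cycle. The Murnaghan-Nakayama rule gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{typeA}]
We use induction on $n$, the case $n\le1$ being clear. Let $Z$ be the right-hand
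side of the formula. Its denominators are polynomials in $Q^{1/2}$ which vanish
only at roots of unity.

Assume first that $m=\nu(u)>0$, and specialize. For $i\ge1$ the lattice $A_i$ has
an oriented basis with first vector $du$. By \ref{trans} (i) and \eqref{span}, it
suffices to prove the formula for $z(\alpha,\nu)$ when $\alpha_i=(1,\bh_i)$ in
this basis and the element inserted at $D_i$ is the braid $\bh_i$. Indeed, once
the motion of the discs is fixed, the $\alpha_i$ can be prescribed freely, and
they determine $\alpha$ up to conjugacy. The element $h$ is now a braid $\bh$ of
$e$ points in $\bbC^\times$. The braid $\bb=\alpha(u)$ is the product of
$\alpha_0(u)$ and a rigid rotation outside $D_0$, and $\alpha(v)$ is the product
of $\alpha_0(v)$ and the inverse image $\widetilde\bh$ of $\bh$.

We let $\bh$ vary over the whole braid group of $\bbC^\times$. This group acts on
$H(\bb F^m)$ by $\bh\mapsto Q^{-l(\widetilde\bh)/2}c_{\widetilde\bh}$, and the
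action commutes with $\alpha_0(v)$ and $F$. The inverse image of $T_i$ is a
product of $d$ half twists, in $d$ discs permuted by $\bb$. In each of these discs
$\bb^d$ induces a power of the full twist. So \ref{trans} (ii), together with
\ref{twist} (ii) and \eqref{hecke} for $\GL_2$, shows that \eqref{quad} holds.
This step is the argument of \cite[10.3]{DM}.

Thus the coefficient of $s_\lambda$ on each side of the formula is, as a function
of $\bh$, a linear combination of characters of simple $\widehat\CH_e$-modules.
These characters remain linearly independent on the monomials
$X_1^{k_1}\cdots X_e^{k_e}$ \cite[Theorem 5.5]{EM}. For such a monomial, the
points outside $D_0$ lie on $e$ concentric circles, and the $i$-th circle turns
according to $\theta=(j,k_i)$. Since $q^{\nu\wedge\theta}=Q^{k_i}t^j$, the formula
follows by applying \ref{layer} to the circles in turn. So $Z$ specializes to
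$z(\alpha,\nu)$ whenever $\nu(u)>0$.

Now let $P$ be a common denominator of $Z$. Take a line $\nu(u')=m>0$, where $u'$
is primitive and $u'\ne\pm u$. Half of this line satisfies $\nu(u)>0$. So
$Pz=PZ$ in the ring of linear combinations of exponential functions on the line.
This ring is free over the ring of Laurent polynomials in $x^{v'/2}$, where
$(u',v')$ is a basis of $A$. Hence $P$ divides $PZ$ as a Laurent polynomial in
$x^{v'/2}$ after the substitution $x^{u'}=q^m$, and the quotient is $z$. The
extreme coefficients of $P$ in this variable are units, so we may divide with
remainder before substituting. The remainder vanishes for all $m>0$, hence is
zero. Thus $Z$ has coefficients in $\bbQ[\frac12A]$, and it specializes to
$z(\alpha,\nu)$ on all these lines. They cover all $\nu\ne0$.
\end{proof}

\begin{remark}
The $d$-th roots of $\bpi$ are the case where $j=1$, $\nu=(1,0)$ and each disc
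contains at most one point. The inverse image of $X_1$ then has eigenvalues
$1,q,\ldots,q^{d-1}$ if $n_0=0$, and $1,q^2,\ldots,q^{d-1},q^{d+1}$ if $n_0=1$ and
$d\ge2$. These are the parameters found in \cite[10.1]{DM}.
\end{remark}

\end{document}
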